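\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\If}{\mathcal{I}_{\boldsymbol{f}}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[The largest pole and the log-canonical threshold]{The largest pole of the zeta function of an analytic mapping, the log-canonical threshold, and polynomial congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

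\begin{abstract}
Let $\ff=(f_1,\dots,f_l)$ be an analytic mapping in $n$ variables over a $p$-adic field $K$, with $\ff(0)=0$. Veys and Z\'u\~niga-Galindo described the poles of its Igusa zeta function by means of a log-principalization. They showed that the largest real part $-\lambda$ of a pole satisfies $\lambda\ge\lct$, where $\lct$ is the log-canonical threshold. We prove the reverse estimate
$\lambda\le\sqrt{n\cdot\lct}\le\sqrt{nl}$
near the origin, for every $p$ larger than a constant depending only on $n$. Equality occurs over every $K$ whenever $n/l$ is a square, and the restriction on $p$ cannot be removed. We deduce an optimal lower bound for the number of solutions of a system of polynomial congruences, with an exponent independent of the degrees. Over $\Fq[[t]]$ we give an explicit bound of this kind in every characteristic. For an arbitrary $p$-adic field and fixed $l$ we show that $\lambda=o(n)$.
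\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\mathbb{Q}_p$, with valuation ring $R_K$, maximal ideal $P_K=\pi R_K$ and residue field $\Fq$. We give $K^l$ the maximum norm $\|\cdot\|$, where $|\pi|=q^{-1}$. Let $\ff=(f_1,\dots,f_l):U\to K^l$ be an analytic mapping on a compact open subset $U$ of $K^n$, and put $\If=(f_1,\dots,f_l)$. The Igusa local zeta function of $\ff$ is
\[
Z_U(s,\ff)=\int_U\|\ff(x)\|^s\,|dx|,\qquad \operatorname{Re}(s)>0 .
\]

Extending Igusa's theorem for $l=1$ \cite{Ig}, Veys and Z\'u\~niga-Galindo proved that the real parts of the poles of $Z_U(s,\ff)$ are among the numbers $-v_i/N_i$, where the $(N_i,v_i)$ are the numerical data of a $K$-analytic log-principalization of $\If$. They also proved that the largest of these numbers, $-\lambda$, does come from a pole, and that it governs the number $N_j(\ff)$ of solutions of $\ff\equiv0 \bmod P_K^j$ \cite[Theorems 2.4 and 2.7, Corollary 2.9]{VZ}.

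This description is not purely geometric, because only the divisors having $K$-points take part in it. The minimum of $v_i/N_i$ over all divisors is the log-canonical threshold $\lct$, which is at most $l$. The comparison in \cite[Remark 2.8]{VZ} is one-sided: $\lambda\ge\lct$, possibly strictly. It bounds $N_j(\ff)$ from above in terms of $\lct$, and it leaves open how far to the left of $-\lct$ the first pole can lie. For $l=1$, Loeser estimated $\lambda$ by invariants of Teissier \cite{Lo}. Segers showed that for $l=1$ and $n\ge2$ no pole has real part below $-n/2$ \cite{Se}, so that $\lambda\le n/2$. The universal upper bounds for $\lambda$ that we know of are all linear in $n$, and over $\mathbb{R}$ a sum of squares shows that nothing better is true. For recent work in other directions, on true poles of the motivic zeta function and on uniform estimates for point counts over finite rings, see \cite{BDSZ} and \cite{Ng}.

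In this paper we give the optimal reverse inequality. We show that near a zero of $\ff$
\[
\lct\le\lambda\le\sqrt{n\cdot\lct}
\]
as soon as $p>p_0(n)$ (see Theorem \ref{main}). There is no hypothesis on the degrees, the number of components, the singularities or the reduction of $\ff$, nor on the ramification of $K$. Reduced norms of division algebras give equality on the right (see Example \ref{sharp}). In particular, for $l=1$ and $p>p_0(n)$, the bound $n/2$ for the first pole improves to $\sqrt n$.

It follows that, for such $p$, a system of $l$ congruences with a $p$-adic solution has at least $Cq^{(n-\sqrt{nl})j}$ solutions modulo $P_K^j$ (see Corollary \ref{cong}). Applied to forms, the theorem contains the result of Ax and Kochen on Artin's conjecture \cite{AK}, and it allows one to replace the number of equations there by the log-canonical threshold (see Corollary \ref{forms}). Over $\Fq[[t]]$ we obtain an explicit bound for $N_j(\ff)$ in every characteristic (see Theorem \ref{charp}).

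The counterexamples to Artin's conjecture show that no prime $p$ can be allowed for all $n$. For an arbitrary fixed $K$ and $l$ we prove that $\lambda=o(n)$ (see Theorem \ref{allp}).

The proof of Theorem \ref{main} constructs a nonzero function of small weighted degree supported on the solutions of $\ff\equiv0\bmod t^m$. It builds on several known ideas. Expanding the unknowns in powers of $t$ is the method of Tsen and Lang \cite{La}. Bounding the support of a function by its degree is the approach of \cite{AF}, \cite{CFS} to Warning's second theorem \cite{Wa}. Rational points are obtained from vanishing theorems in \cite{Fu} and \cite{Ko}. The passage to analytic germs uses the limits of ideals of de Fernex and Musta\c{t}\u{a} \cite{dFM}.

\section{The largest real part of the poles}

\subsection{Log-principalizations and rational points}

Let $F$ be a field of characteristic zero, put $\fm=(x_1,\dots,x_n)$, and let $\fa\subseteq\fm$ be a nonzero ideal of $F[[x]]$. Take a log-principalization $\sigma:Y\to\operatorname{Spec}F[[x]]$. Thus $Y$ is regular, $\sigma^*\fa$ is the ideal of $\sum N_iE_i$, the relative canonical divisor is $\sum(v_i-1)E_i$, and the $E_i$ are regular prime divisors with normal crossings. We call $E_i$ \emph{rational} if it contains an $F$-point of $\sigma^{-1}(0)$. We put
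\[
\lct(\fa)=\min_i\frac{v_i}{N_i},\qquad
\lambda_F(\fa)=\min_{E_i\text{ rational}}\frac{v_i}{N_i}.
\]
For an ideal of polynomials or of analytic germs, these symbols refer to the ideal it generates in $F[[x]]$. So all thresholds are taken at the origin. We use the following properties of $\lct$ (see \cite{Laz}, \cite{dFM}, and \cite{dFEM} for the last one).
\begin{itemize}
\item[(L1)] $\lct(\fa)$ is at least $1/\ord_0(\fa)$ and at most the height of $\fa$.
\item[(L2)] $0\le\lct(\fa+\fm^D)-\lct(\fa)\le n/D$ for all $D\ge1$.
\item[(L3)] For fixed $n$ and varying $F$ and $\fa$, the numbers $\lct(\fa)$ contain no infinite strictly increasing sequence.
\end{itemize}

For a nonzero $K$-analytic germ $\ff$ with $\ff(0)=0$ we put
\[
\lambda_0(\If)=\sup\{s>0\mid \|\ff\|^{-s}\text{ is integrable near }0\}.
\]
By \cite[Theorem 2.7]{VZ} and its proof, $-\lambda_0(\If)$ is the largest real part of a pole of $Z_U(s,\ff)$ for all sufficiently small $U\ni0$. Enlarging the ideal can only increase $\lambda_0$. If $\If$ contains a power of $\fm$, it is generated by polynomials, and the $K$-points of an algebraic log-principalization form an analytic one. Hence $\lambda_0(\If)=\lambda_K(\If)$ in that case.

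\begin{lemma}\label{basic}
(1) $\lambda_F(\fa)$ is finite and independent of $\sigma$.

\noindent(2) There are constants $\lambda',\lambda''$ such that $\lambda_F(\fa+\fm^D)=\lambda'+\lambda''/D$ for all large $D$.

\noindent(3) Fix $n$ and $D$. On the ideals with $\fm^D\subseteq\fa\subseteq\fm$, the invariants $\lct$ and $\lambda_F$ take finitely many values. Each value is characterized by a first-order formula, in the language of rings and independent of $F$, in the coefficients of generators of $\fa$ modulo $\fm^D$.
\end{lemma}

\begin{proof}
(1) By the Lang--Nishimura lemma, a rational point of a regular scheme lifts along any proper birational morphism. So $\sigma^{-1}(0)$ has an $F$-point, which lies on some $E_i$ with $N_i>0$. For the same reason, if a second log-principalization $Y'$ dominates $Y$, the strict transform of a rational $E_i$ is rational.

Conversely, let $E'\subset Y'$ be a prime divisor with numerical data $(N',v')$, containing an $F$-point above $y\in\sigma^{-1}(0)$. Put $I(y)=\{i\mid y\in E_i\}$ and $w_i=\ord_{E'}(E_i)$. Then
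\begin{equation}\label{disc}
N'=\sum_{i\in I(y)}N_iw_i,\qquad v'\ge\sum_{i\in I(y)}v_iw_i .
\end{equation}
All $E_i$ with $i\in I(y)$ are rational, so $E'$ does not lower the minimum.

(2) Let $\sigma$ principalize both $\fa$ and $\fm$, and put $M_i=\ord_{E_i}(\fm)$. We claim that
\[
\lambda_F(\fa+\fm^D)=\min_y\ \min\Big\{\sum v_iw_i\ \Big|\ w\in\mathbb{R}_{\ge0}^{I(y)},\ \sum N_iw_i\ge1,\ \sum M_iw_i\ge\frac1D\Big\},
\]
where $y$ runs over the $F$-points of $\sigma^{-1}(0)$. The inequality $\ge$ follows from \eqref{disc}, applied to $\fa$ and to $\fm$. For the other one, note that the minimum is attained at a rational vector $w$. The monomial valuation with weights proportional to $w$ is extracted by blowing up intersections of components, and the resulting divisor has an $F$-point above $y$. This proves the claim. Only finitely many sets $I(y)$ occur, and the value of each linear program is piecewise linear in $1/D$.

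(3) The generators are parametrized by an affine space over $\mathbb{Q}$. Principalization at generic points, generic smoothness and noetherian induction divide this space into finitely many strata, each carrying a simultaneous log-principalization whose divisors are smooth and surjective over the stratum. On a stratum $\lct$ is constant, and $\lambda_F$ is determined by which fibres of these divisors have $F$-points.
\end{proof}

\subsection{The largest pole and the log-canonical threshold}

The following is our main result. It is proved in Section \ref{sproof}.

\begin{theorem}\label{main}
For every $n$ there is a number $p_0(n)$ with the following property. Let $K$ be a $p$-adic field with $p>p_0(n)$, and let $\ff=(f_1,\dots,f_l)$ be a nonzero $K$-analytic germ at $0\in K^n$ with $\ff(0)=0$. Then
\[
\lambda_0(\If)\le\sqrt{n\cdot\lct(\If)}\le\sqrt{nl}.
\]
\end{theorem}

Together with \cite[Theorem 2.7 and Remark 2.8]{VZ}, this places the largest real part of a pole of $Z_U(s,\ff)$, for small $U$, in the interval $[-\sqrt{n\cdot\lct(\If)},\,-\lct(\If)]$.

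If the $f_i$ are forms of degree $d$ without a nontrivial common zero in $K^n$, then $\|\ff(x)\|$ is comparable to $\|x\|^d$, and so
\begin{equation}\label{aniso}
\lambda_0(\If)=n/d .
\end{equation}

\begin{example}\label{sharp}
Every $K$ has a central division algebra of degree $d$. Its reduced norm $\mathcal N$ is a form of degree $d$ in $d^2$ variables with no nontrivial zero. Over an algebraic closure $\mathcal N$ becomes the determinant, so $\lct(\mathcal N)=1$. Let $\ff$ consist of $l$ copies of $\mathcal N$ in disjoint sets of variables. Then $n=ld^2$ and $\lct(\If)=l$, and \eqref{aniso} gives $\lambda_0(\If)=ld$. So both inequalities of Theorem \ref{main} are equalities. For arbitrary $n\ge l$, adding unused variables gives examples with $\lambda_0=l\lfloor\sqrt{n/l}\rfloor$.
\end{example}

\begin{corollary}\label{forms}
Let $p>p_0(n)$, and let $f_1,\dots,f_l\in K[x_1,\dots,x_n]$ be nonzero forms of degree $d$. If $n>d^2\lct(\If)$, they have a nontrivial common zero in $K^n$. This holds in particular if their zero scheme has a component of codimension $e$ with $n>d^2e$.
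\end{corollary}

\begin{proof}
Combine Theorem \ref{main}, \eqref{aniso} and (L1).
\end{proof}

For small thresholds, the theorem implies a stronger estimate. The powers of $\mathcal N$ show that it is optimal up to the factor $3$.

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, $\lambda_0(\If)\le3\sqrt n\,\lct(\If)$.
\end{corollary}

\begin{proof}
By (L2) it suffices to treat $\fa=\If+\fm^D$. Put $c=\lct(\fa)$. If $c\ge1/9$, then $\sqrt{nc}\le3\sqrt n\,c$. Otherwise choose an integer $r$ with $1/3<rc\le1/2$, and let $\fb=\mathcal J(\fa^{1/r})$ be the multiplier ideal. Subadditivity \cite[Theorem 9.5.20]{Laz} gives $\fa\subseteq\mathcal J(\fa)\subseteq\fb^r$. If $E$ is a divisor with $v/N=c$, then $\ord_E(\fb)>N/r-v\ge v$. So $\fb\subseteq\fm$ and $\lct(\fb)\le1$. Hence $\lambda_0(\fa)\le\lambda_0(\fb)/r\le\sqrt n/r\le3\sqrt n\,c$.
\end{proof}

\subsection{Number of solutions of polynomial congruences}

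\begin{corollary}\label{cong}
Let $p>p_0(n)$. Let $f_1,\dots,f_l\in R_K[x_1,\dots,x_n]$, not all zero, have a common zero in $R_K^n$, and let $c\le l$ be the log-canonical threshold of $\If$ at that zero. Then there is a constant $C>0$, depending on $\ff$, such that
\[
N_j(\ff)\ge C\,q^{(n-\sqrt{nc})j}\qquad\text{for all }j\ge1.
\]
\end{corollary}

\begin{proof}
Move the zero to the origin. Integrating near a general point of a divisor with $v/N=\lambda_0$, as in the proof of \cite[Theorem 2.7]{VZ}, gives $q^{-nj}N_j(\ff)\ge C'q^{-\lambda_0j}$ for $j$ in an arithmetic progression. The left side is non-increasing in $j$, so the estimate holds for all $j$ with a smaller constant. Now apply Theorem \ref{main}.
\end{proof}

\section{Congruences over $\Fq[[t]]$ and multiplier ideals}

\subsection{Functions of small weight}

Write $x_i(t)=\sum_jx_{ij}t^j$ and give the variable $x_{ij}$ weight $j$. The weight of a polynomial is the largest weight of its monomials. If $f$ is a polynomial whose coefficients are power series in $t$, the coefficient of $t^e$ in $f(x(t))$ has weight at most $e$.

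Every function $\Fq^r\to\Fq$ is given by a unique \emph{reduced} polynomial, that is, one of degree less than $q$ in each variable. The weight of the function is the weight of this polynomial. Reducing a polynomial does not increase its weight.

\begin{lemma}\label{count}
Let $0\le a\le m$, and let $\phi$ be a nonzero function of the variables $x_{ij}\in\Fq$, $1\le i\le n$, $a\le j<m$, of weight at most $(q-1)W$. Then $\phi$ is nonzero at no fewer than $q^{nm-\kappa}$ points, where $\kappa$ is a real number with
\[
\kappa(\kappa-n)\le 2nW+n^2a(a-1).
\]
\end{lemma}

\begin{proof}
Let $\prod x_{ij}^{e_{ij}}$ be the lexicographically leading monomial of the reduced polynomial of $\phi$. By induction on the number of variables, $\phi$ is nonzero at no fewer than $\prod(q-e_{ij})$ points. Concavity of the logarithm gives $q-e\ge q^{1-e/(q-1)}$ for $0\le e\le q-1$.

Put $\eta_j=n$ for $0\le j<a$ and $\eta_j=\sum_ie_{ij}/(q-1)$ for $a\le j<m$. Put $\kappa=\sum_j\eta_j$. Then $\prod(q-e_{ij})\ge q^{nm-\kappa}$. The step function $\eta$ equal to $\eta_j$ on $[j,j+1)$ has values in $[0,n]$ and integral $\kappa$. Therefore
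\[
\frac{\kappa^2}{2n}\le\int_0^m u\,\eta(u)\,du=\frac\kappa2+\sum_jj\eta_j\le\frac\kappa2+\frac{na(a-1)}2+W.\qedhere
\]
\end{proof}

\begin{theorem}\label{charp}
Let $q$ be any prime power, let $l\le n$, and let $f_1,\dots,f_l\in\Fq[[t]][x_1,\dots,x_n]$. If the system $\ff\equiv0\bmod t^m$ has a solution, then it has at least $q^{(n-\sqrt{nl})(m-1)}$ solutions modulo $t^m$.
\end{theorem}

\begin{proof}
Let $f_{i,e}$ be the coefficient of $t^e$ in $f_i(x(t))$. The characteristic function of the set of solutions is $\prod_i\prod_{e<m}(1-f_{i,e}^{q-1})$. Lemma \ref{count}, with $a=0$ and $W=lm(m-1)/2$, gives $\kappa(\kappa-n)\le nlm(m-1)$. Since $l\le n$, the number $\kappa_0=n+\sqrt{nl}\,(m-1)$ satisfies $\kappa_0(\kappa_0-n)\ge nlm(m-1)$. Hence $\kappa\le\kappa_0$.
\end{proof}

\subsection{A Chevalley--Warning theorem for multiplier ideals}\label{ultra}

To replace $l$ by $\lct$ we need other functions of small weight.

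Let $k$ be an ultraproduct of finite fields $\Fq$ that has characteristic zero. The words ``almost all'' refer to the ultrafilter. Finitely many schemes, morphisms and coherent sheaves of finite type over $k$ are defined over a finitely generated subring of $k$. They therefore have reductions over almost all $\Fq$. By spreading out, smoothness, normal crossings and the vanishing of coherent cohomology on projective schemes pass to almost all reductions. By \L o\'s's theorem, a scheme has a $k$-point if and only if almost all its reductions have $\Fq$-points.

\begin{proposition}\label{CW}
Give $y_1,\dots,y_r$ positive integral weights $w_1,\dots,w_r$. Let $\fb\subseteq k[y]$ be a nonzero ideal generated by polynomials of weight at most $\delta\in\mathbb N$. Let $b>0$ be rational, and let $V$ be the zero scheme of the multiplier ideal $\mathcal J(\fb^b)$. Then, for almost all $q$, the characteristic function of $V(\Fq)$ has weight at most $(q-1)b\delta$.
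\end{proposition}

\begin{proof}
Put $\Sigma=w_1+\dots+w_r$. We may assume $b\delta<\Sigma$, since every function has weight at most $(q-1)\Sigma$. Put $e=\lceil\Sigma-b\delta\rceil$, so that $0<e\le\Sigma$ and $\Sigma+1-e>b\delta$.

Add a variable $y_0$ of weight $w_0=1$, and homogenize the generators of $\fb$ to weight $\delta$. Let $J\subseteq k[y_0,\dots,y_r]$ be the multiplier ideal, with exponent $b$, of the ideal they generate. It is homogeneous. Put
\[
\mathbb P=\operatorname{Proj}k[y_0,\dots,y_r],\qquad A=k[y_0,\dots,y_r]/J,\qquad X=\operatorname{Proj}A,
\]
and let $\mathcal F$ be the sheaf on $X$ associated to $A(-e)$. The open subset $y_0\ne0$ of $X$ is $V$. We claim that
\begin{equation}\label{van}
H^i(X,\mathcal F)=0\quad\text{for all }i\ge0.
\end{equation}

To prove this we may work over $\mathbb C$. Substitute $y_i=z_i^{w_i}$, and let $J'\subseteq\mathbb C[z_0,\dots,z_r]$ be the multiplier ideal, with exponent $b$, of the resulting forms of degree $\delta$. Nadel's vanishing theorem \cite[Section 9.4]{Laz} on ordinary projective space gives
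\[
H^i\big(\mathbb P^r,J'\otimes\omega_{\mathbb P^r}(j)\big)=0\quad\text{for }i>0,\ j>b\delta .
\]
The description of multiplier ideals by square integrability shows that $J\,dy_0\cdots dy_r$ is the invariant part of $J'\,dz_0\cdots dz_r$ under the group $\prod\mu_{w_i}$. Taking $j=\Sigma+1-e$, we get $H^i(\mathbb P,J(-e)^\sim)=0$ for $i>0$. All cohomology of $\mathcal O_{\mathbb P}(-e)$ vanishes, because $0<e\le\Sigma$. This proves \eqref{van}, which then also holds over almost all $\Fq$.

Fix such a $q$. We use Fulton's trace formula \cite{Fu}. It says that if $u$ is an additive endomorphism of a coherent sheaf $\mathcal F$ on a projective $\Fq$-scheme $X$, with $u(gs)=g^qu(s)$ for all local functions $g$, then
\[
\sum_{P\in X(\Fq)}\Tr\big(u\mid\mathcal F_P/\fm_P\mathcal F_P\big)=\sum_i(-1)^i\Tr\big(u\mid H^i(X,\mathcal F)\big).
\]
Let $h$ be a monomial in $y_1,\dots,y_r$ of weight less than $(q-1)e$. Multiply it by a positive power of $y_0$ to obtain $\tilde h$ of weight $(q-1)e$, and put $u(s)=\tilde hs^q$. At $P\in V(\Fq)$ the sheaf $\mathcal F$ is free on $y_0^{-e}$, and the local trace is $h(P)$. Suppose instead that $y_0(P)=0$, and choose $i$ with $y_i(P)\neq0$. Then a high iterate of $u$ maps $\mathcal F_P$ into $(y_0^{w_i}/y_i)\mathcal F_P\subseteq\fm_P\mathcal F_P$, so the local trace is zero. By \eqref{van},
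\begin{equation}\label{sum}
\sum_{P\in V(\Fq)}h(P)=0 .
\end{equation}

Finally, let $\gamma\prod y_i^{e_i}$, with $\gamma\ne0$, be a term of largest weight in the reduced polynomial of the characteristic function of $V(\Fq)$. Suppose that this weight exceeds $(q-1)b\delta$. Then $h=\prod y_i^{q-1-e_i}$ has weight less than $(q-1)e$. The sum of $h\prod y_i^{e'_i}$ over $\Fq^r$ vanishes unless $e_i'\ge e_i$ for all $i$. By maximality of the weight, only our term contributes to \eqref{sum}. That sum is therefore $(-1)^r\gamma\ne0$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

\subsection{Equal characteristic zero}

Let $k$ be as in Section \ref{ultra}, and let $L$ be the henselization of $k(t)$ at $t=0$.

\begin{proposition}\label{key}
Let $\fa\subset L[x]$ be an ideal with $\fm^{D'}\subseteq\fa\subseteq\fm$ for some $D'$. Then for every $D\ge1$,
\[
\lambda_L(\fa+\fm^D)^2\le n\cdot\lct(\fa)+\frac{n^2}{D^2}.
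\]
\end{proposition}

\begin{proof}
Put $c=\lct(\fa)$ and $\lambda=\lambda_L(\fa+\fm^D)$. Fix rational numbers $b>c$ and $0<s<\lambda$.

Choose generators $f_1,\dots,f_l$ of $\fa$ that have integral coefficients and include the monomials of degree $D'$. The coefficients are regular functions on a smooth affine curve $T$ over $k$, where $t:T\to\mathbb A^1$ is \'etale and vanishes only at a $k$-point $o$. We expand them as power series in $t$ at $o$. Let $\fc\subset\mathcal O(T)[x]$ be generated by the $f_i$ and the monomials of degree $D$. Let $\mu_q(m)$ be the measure of the set of $x\in\Fq[[t]]^n$ at which the reduction of $\fc$ has order at least $m$. We estimate $\mu_q(m)$ from both sides.

Fix a log-principalization $\sigma:\mathcal Y\to T\times\mathbb A^n$ of $t\fc$ over $k$ that is an isomorphism outside the zeros of $t\fc$. For its divisors $E_i$, let $N_i=\ord_{E_i}(\fc)$ and let $v_i-1$ be the order of the Jacobian. Put $N_*=\max N_i$.

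\medskip\noindent\textbf{Claim 1.} \emph{For almost all $q$ and all $m$, we have $\mu_q(m)\le q^{\,n+1-s(m-N_*)}$.}

\smallskip
A nonzero $x\in\Fq[[t]]^n$ lifts to a unique formal section of $\mathcal Y\to T$. This section passes through an $\Fq$-point $P$ above $o$, at which $\mathcal Y\to T$ is necessarily smooth. So there are local coordinates $t,y_1,\dots,y_n$ at $P$ in which the divisors through $P$ are $E_0=\{t=0\}$ and, say, $E_i=\{y_i=0\}$ for $1\le i\le r$.

For almost all $q$, each $E_i$ with $i\ge1$ that arises in this way has a $k$-point above $o$ at which it is smooth over $T$. By Hensel's lemma its generic fibre has an $L$-point. Hence $v_i\ge\lambda N_i$, and so $v_i-sN_i>0$.

The sections through $P$ correspond to $y\in(t\Fq[[t]])^n$. If $\ord y_i=w_i$, then $\fc$ has order $N_0+\sum N_iw_i$ and the Jacobian has order at least $\sum(v_i-1)w_i$. By the change of variables formula, $P$ contributes to $\mu_q(m)$ at most
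\[
\sum_{\substack{w_1,\dots,w_r\ge1\\ \sum N_iw_i\ge m-N_*}}q^{-\sum v_iw_i}\le q^{-s(m-N_*)}\prod_{i=1}^r\sum_{w\ge1}q^{-(v_i-sN_i)w}.
\]
For large $q$ the last product is at most $1$, and there are at most $q^{n+1}$ points $P$. This proves Claim 1.

\medskip
Now consider $x_i(t)=\sum_{1\le j<m}x_{ij}t^j$. For $j\le m$, let $I_j\subset k[x_{ij}]$ be generated by the coefficients of $t^0,\dots,t^{j-1}$ in all the $f_i(x(t))$. Let $S_m\subseteq\mathbb A^{n(m-1)}$ be the zero scheme of $I_m$. Choose a divisor computing $\lct(\fa)$, with numerical data $(N,v)$, so that $c=v/N$.

\medskip\noindent\textbf{Claim 2.} \emph{If $m=Nw$ with $w\ge1$, then $S_m$ has a component through $0$ of codimension at most $cm$.}

\smallskip
For a geometric point $z$ of $T$, expanding the coefficients in $\tau=t-t(z)$ defines in the same way a scheme $S_{m,z}$. These schemes are the fibres of a closed subscheme of $T\times\mathbb A^{n(m-1)}$ containing $T\times\{0\}$, and $S_{m,o}=S_m$. By upper semicontinuity of the local dimension of fibres, it suffices to treat a general $z$.

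Near such a $z$, a log-principalization of $\fa$ spreads out smoothly over $T$. At a general point above $z$ of the chosen divisor, it is given in formal coordinates by $x=g(\tau,y)$, where
\[
y_1\mid g,\qquad y_1^N\mid f_i(g),\qquad \det(\partial g/\partial y)=\text{unit}\cdot y_1^{v-1}.
\]
Let $\Lambda$ be the lattice of vectors $y(\tau)$ with $\ord y_1\ge w$ and $\ord y_i\ge1$ for $i>1$. Then $g$ induces a polynomial map from the image of $\Lambda$ modulo $\tau^m$ to $S_{m,z}$, sending $0$ to $0$. Its differential at $y=(\tau^w,0,\dots,0)$ is multiplication by $\partial g/\partial y$, and the lattice $(\partial g/\partial y)\Lambda$ has colength
\[
(v-1)w+w+n-1=cm+n-1 .
\]
So the image of this map is irreducible, contains $0$, and has dimension at least $nm-cm-n+1$. This proves Claim 2.

\medskip\noindent\textbf{Claim 3.} \emph{There are arbitrarily large $m$ such that, for almost all $q$,}
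\[
\mu_q(m)\ge q^{-n-\sqrt{nbm^2+n^2\lceil m/D\rceil^2}} .
\]

Take any $m_0>D'$, so that $I_j\neq0$ for $j>m_0$. For $m\ge m_0$ let $V_m$ be the zero scheme of the multiplier ideal
\[
\mathcal J\big((I_{m_0+1}I_{m_0+2}\cdots I_m)^b\big),
\]
with $V_{m_0}=\varnothing$. Multiplier ideals are compatible with adding unused variables, so we may regard both $V_{m-1}$ and $V_m$ as subschemes of $\mathbb A^{n(m-1)}$.

The product $I_{m_0+1}\cdots I_m$ has order at least $m-m_0$ along every component of $S_m$. If $N\mid m$ and $b(m-m_0)\ge cm$, it follows that $V_m$ contains the component found in Claim 2, and hence $0$. So there is a least $m>m_0$ with $0\in V_m$. Fix this $m$. We have $V_{m-1}\subseteq V_m$, and the two agree outside $S_m$.

Let $\phi$ be the characteristic function of $V_m(\Fq)$ minus that of $V_{m-1}(\Fq)$. For almost all $q$, it is supported on $S_m(\Fq)$ and satisfies $\phi(0)=1$. Both products of ideals are generated in weight at most $m(m-1)/2$. By Proposition \ref{CW}, $\phi$ has weight at most $(q-1)bm^2/2$.

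Put $a=\lceil m/D\rceil$ and restrict $\phi$ to the subspace where $x_{ij}=0$ for $j<a$. The restriction is nonzero, and $\fc$ has order at least $m$ at every point of its support. Lemma \ref{count} gives $\mu_q(m)\ge q^{-\kappa}$ with $\kappa(\kappa-n)\le nbm^2+n^2a^2$. This proves Claim 3.

\medskip
Claims 1 and 3 show that, for arbitrarily large $m$,
\[
s(m-N_*)-n-1\le n+\sqrt{nbm^2+n^2\lceil m/D\rceil^2}.
\]
Hence $s^2\le nb+n^2/D^2$. Now let $s\to\lambda$ and $b\to c$.
\end{proof}

\subsection{Passage to $p$-adic fields}

The error term in Proposition \ref{key} is quadratic in $1/D$, while Lemma \ref{basic}(2) is linear in $1/D$. This is what makes $p_0$ independent of the degree.

\begin{proof}[Proof of Theorem \ref{main}]
The second inequality follows from (L1). Suppose that no $p_0(n)$ exists for the first. Then there are $p$-adic fields $K_i$, with residue characteristics tending to infinity, and ideals $\mathcal I_i$ of $K_i$-analytic germs in $n$ variables, such that
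\begin{equation}\label{contra}
\lambda_0(\mathcal I_i)^2>nc_i,\qquad c_i=\lct(\mathcal I_i).
\end{equation}
If $\mathcal I_i$ has order $\mu$ at $0$, then $\lambda_0(\mathcal I_i)\le\lambda_0(\fm^\mu)=n/\mu$ and $c_i\ge1/\mu$. So \eqref{contra} forces $\mu<n$.

Fix a nonprincipal ultrafilter, and let $K^*$ be the ultraproduct of the $K_i$. It is a henselian valued field whose value group is elementarily equivalent to $\mathbb Z$. Its residue field $k$ is an ultraproduct of finite fields and has characteristic zero. By the Ax--Kochen--Ershov theorem \cite{AK}, $K^*$ is elementarily equivalent to the henselization $L$ of $k(t)$. For fixed $D$ and $D'$, Proposition \ref{key} is a first-order statement by Lemma \ref{basic}(3). It therefore holds over $K^*$.

For each $D$, the ultraproduct of the subspaces $(\mathcal I_i+\fm^D)/\fm^D$ defines an ideal $\fa_D\supseteq\fm^D$ of $K^*[[x]]$. We have $\fa_{D'}+\fm^D=\fa_D$ for $D'\ge D$. By completeness, $\fa=\bigcap_D\fa_D$ satisfies $\fa+\fm^D=\fa_D$. This ideal is nonzero, because its order is less than $n$. Put $c=\lct(\fa)>0$. By Lemma \ref{basic}(3) and \L o\'s's theorem, for each $D$ and almost all $i$,
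\begin{equation}\label{los}
\lambda_0(\mathcal I_i+\fm^D)=\lambda_{K^*}(\fa_D),\qquad \lct(\mathcal I_i+\fm^D)=\lct(\fa_D).
\end{equation}
By (L2), the $c_i$ converge to $c$ along the ultrafilter. By (L3), $c_i\ge c$ for almost all $i$.

Apply Proposition \ref{key} to $\fa_{D'}$ and let $D'\to\infty$. With Lemma \ref{basic}(2) this gives, for all large $D$,
\[
\Big(\lambda'+\frac{\lambda''}{D}\Big)^2=\lambda_{K^*}(\fa_D)^2\le nc+\frac{n^2}{D^2}.
\]
Hence either $\lambda'<\sqrt{nc}$, or $\lambda'=\sqrt{nc}$ and $\lambda''\le0$. In both cases $\lambda_{K^*}(\fa_D)\le\sqrt{nc}$ for some $D$. By \eqref{los}, for almost all $i$,
\[
\lambda_0(\mathcal I_i)\le\lambda_0(\mathcal I_i+\fm^D)\le\sqrt{nc}\le\sqrt{nc_i}.
\]
This contradicts \eqref{contra}.
\end{proof}

\section{Small residue characteristic}

\begin{example}\label{artin}
Terjanian \cite{Te} found a quartic form in $18$ variables with no nontrivial zero over $\mathbb Q_2$. By \eqref{aniso} it has $\lambda_0=9/2>\sqrt{18}$. For every prime $p$ there are infinitely many $d$ for which some form of degree $d$ in $n>\exp(\sqrt d)$ variables has no nontrivial zero over $\mathbb Q_p$ \cite{AKa}, \cite{LM}. Such a form has $\lambda_0>n/(\log n)^2$. So $p_0(n)$ must tend to infinity with $n$, and over a fixed $\mathbb Q_p$ no bound $O(n^{1-\varepsilon})$ holds.
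\end{example}

Nevertheless, the growth is sublinear over every $p$-adic field.

\begin{theorem}\label{allp}
Let $K$ be any $p$-adic field, and let $l,D\ge1$. There is a constant $B=B(K,l,D)$ such that
\[
\lambda_0(\If)\le n/D+B
\]
for all $n$ and all nonzero analytic germs $\ff:(K^n,0)\to(K^l,0)$. In particular $\lambda_0(\If)=o(n)$, uniformly in $\ff$, for fixed $K$ and $l$.
\end{theorem}

\begin{proof}
By Brauer's theorem \cite{Br}, there is an integer $B$ such that any system of at most $lD$ forms over $K$, of positive degrees less than $D$, in more than $B$ variables has a nontrivial zero. Since $\lambda_0\le n$, we may assume $n>B$. After rescaling, the $f_i$ are power series over $R_K$ converging on $R_K^n$.

Let $\mathcal Z\subseteq R_K^n$ be the set of primitive common zeros of the homogeneous parts of degree less than $D$ of the $f_i$. Every direct summand of $R_K^n$ of rank $B+1$ contains an element of $\mathcal Z$ and its multiples by units. So, among the primitive vectors of this summand modulo $\pi^m$, a proportion of at least $(1-q^{-1})q^{-Bm}$ comes from $\mathcal Z$. Averaging over $GL_n(R_K)$, which is transitive on primitive vectors, we find that $\mathcal Z+\pi^mR_K^n$ has measure at least $(1-q^{-1})^2q^{-Bm}$.

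Put $a=\lceil m/D\rceil$. On the set $\pi^a(\mathcal Z+\pi^mR_K^n)$ we have $\|\ff\|\le q^{-m}$. If $\|\ff\|^{-s}$ is integrable near $0$, it follows that $q^{sm-na-Bm}$ is bounded as $m\to\infty$. Hence $s\le n/D+B$.
\end{proof}

\begin{remark}
Some questions remain open. Our proof gives no value for $p_0(n)$. When $p>p_0(n)$, $l\le n$ and $n/l$ is not a square, we have determined the supremum of $\lambda_0$ only up to an error less than $l$. For fixed $K$, there is a gap between Example \ref{artin} and Theorem \ref{allp}. By \eqref{aniso}, any upper bound that narrows it also bounds the number of variables of a form over $K$ without nontrivial zeros.
\end{remark}

\end{document}
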